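\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\N{\mathbb N}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\A{\mathcal A}
\def\K{\mathcal K}

\begin{document}

\title[The divisor function at consecutive integers]{Characteristic factors and the divisor function at consecutive integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\tau(n)$ be the number of divisors of $n$ and $\omega(n)$ the number of its distinct prime factors. Erd\H{o}s conjectured that $\tau$ is constant on arbitrarily long runs of consecutive integers. In \cite{HB} Heath-Brown showed that there are infinitely many runs of length two. We prove the conjecture. More generally, for all positive rationals $r_1,\ldots,r_k$ and integers $a_1,\ldots,a_k$, the equations $\tau(n+j)=r_j\tau(n)$, $\omega(n+j)=\omega(n)+a_j$ $(1\le j\le k)$ have $\gg x/(\log\log x)^{C(k)}$ common solutions $n\le x$. We deduce this from a saturation theorem for the exponent patterns of consecutive integers, in analogy with the passage from characteristic factors to independence in the work of Cai and Shao \cite{CS}. We also show that every pattern of residues of $\omega$, of any length and to any modulus, occurs with positive lower density.
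\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Cai and Shao \cite{CS} showed how a characteristic factor of a minimal system forces independence along arithmetic progressions. In this paper we establish an analogous statement in multiplicative number theory, and prove a conjecture of Erd\H{o}s on the divisor function.

\subsection{The divisor function at consecutive integers}\
\medskip

In 1952 Erd\H{o}s and Mirsky \cite{EM} raised the problem of estimating the longest run of consecutive integers up to $x$ having the same number of divisors. They could not show that $\tau(n)=\tau(n+1)$ has infinitely many solutions. Erd\H{o}s conjectured that there are runs of every length (see \cite[B18]{Guy}).

The case of two integers is now well understood. Spiro \cite{Sp} proved that $\tau(n)=\tau(n+5040)$ infinitely often, and Heath-Brown \cite{HB} proved that $\tau(n)=\tau(n+1)$ infinitely often. The number of solutions up to $x$ is $\gg x/(\log\log x)^3$ by Hildebrand \cite{Hi}, and $\ll x/(\log\log x)^{1/2}$ by Erd\H{o}s, Pomerance and S\'ark\"ozy \cite{EPS3}. Schlage-Puchta \cite{SP} solved $\omega(n)=\omega(n+1)$. Goldston, Graham, Pintz and Y{\i}ld{\i}r{\i}m \cite{GGPY} obtained solutions with specified values, such as $\tau(n)=\tau(n+1)=24$. Recently, Eberhard \cite{Eb} showed that $\tau(n+1)/\tau(n)$ takes every positive rational value infinitely often, and Tao and Ter\"av\"ainen \cite{TT25} found the asymptotic number of solutions of $\tau(n)=\tau(n+1)$ at almost all scales.

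For three or more integers, runs of particular lengths have been found by computer. We know of no earlier proof that there are infinitely many runs of length three, or that the lengths are unbounded.

\medskip

We show that for every $k\in\N$ there is $C(k)$ such that, for large $x$,
\begin{equation}\label{eq-runs}
\#\{n\le x:\ \tau(n)=\tau(n+1)=\cdots=\tau(n+k)\}\gg_k \frac{x}{(\log\log x)^{C(k)}}.
\end{equation}
By \cite{EPS3} this is sharp apart from the value of $C(k)$. The same lower bound holds when the ratios $\tau(n+j)/\tau(n)$ and the differences $\omega(n+j)-\omega(n)$ are all prescribed arbitrarily (Theorem \ref{thm-tau}). For the problem of Erd\H{o}s and Mirsky, we show that $[1,x]$ contains a run of length
\[
\gg \frac{\log\log x}{(\log\log\log x)^2}
\]
on which $\tau$ is constant (Theorem \ref{thm-long}). All results in this paper are unconditional.

\subsection{Characteristic factors and independence}\
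\medskip

In Glasner's theory \cite{G94}, a factor $\pi:X\to Y$ of a minimal system is characteristic if, for generic $x$, the closure of the set of progressions $(T^nx,\ldots,T^{kn}x)$ is a union of fibres of $\pi\times\cdots\times\pi$. Cai and Shao \cite{CS} extended Glasner's theorem to products of finitely many minimal systems. They then used it as a source of independence: once a whole fibre lies in the closure, every pattern formed inside that fibre occurs along a progression \cite[Section 7]{CS}. One does not need to know which fibre it is.

We state our result in these terms for the exponent pattern $\sigma(n)$, which records for each $a\ge 1$ how many primes divide $n$ exactly $a$ times. The factor is $\Omega(n)$, the number of prime factors counted with multiplicity. Let $N_k$ be the set of vectors
\[
\big(\sigma(n+1)-\sigma(n),\ \ldots,\ \sigma(n+k)-\sigma(n)\big)
\]
that occur for infinitely many $n$. Passing from $\sigma$ to $\Omega$ maps $N_k$ into $\Z^k$. We prove that $N_k$ contains the entire fibre over every point of a syndetic subset of $\Z^k$ (Corollary \ref{cor-sat}). We cannot say which points these are. But $\tau$ and $\omega$ take all possible patterns on each single fibre, and so their independence follows.

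\subsection{Sign patterns}\
\medskip

Tao and Ter\"av\"ainen \cite{TT19} proved that $(\omega(n+1),\omega(n+2),\omega(n+3))$ takes each value modulo $3$ on a set of positive lower density. We prove the same for every length and every modulus (Theorem \ref{thm-sign}). In particular, every sign pattern of $(-1)^{\omega(n)}$ has positive lower natural density.

\subsection{The method and its sources}\
\medskip

If $D$ divides $y$, then the progression $y,y+D,\ldots,y+kD$ is $D$ times a run of consecutive integers. We build a finite family of such progressions with far more progressions than points. A sieve bounds the number of unknown prime factors at the points, but does not determine it. So each progression makes a guess at these numbers in advance. Since there are so many progressions, the guesses can be chosen so that one of them is always right. Finally, the primes dividing $D$ let us change the exponent patterns of one run, inside a fibre, without changing the differences of exponent patterns along the other runs. We use this freedom to make each run a solution whenever its guess is right.

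In outline the proof resembles that of \cite{CS}: pass to a product, prove saturation over a factor, and read off independence inside a fibre. No dynamical theorem is applied, since $\sigma$ does not come from a minimal system. The ingredients have the following origins.
\begin{itemize}
\item Sieving many linear forms, any two of which yield consecutive integers, is Heath-Brown's method \cite{HB}. Adjusting such forms by extra prime factors also appears there and in \cite{GGPY}.
\item The family of progressions in Section \ref{sec-AP} is the quadratic residue example of Green and Ruzsa \cite{GR} for the arithmetic Kakeya problem. They also place progressions on multiples of their differences by the Chinese remainder theorem, in connection with a problem of Erd\H{o}s and Selfridge.
\item Varying the small prime factors, so as to lose only a power of $\log\log x$, goes back to \cite{EPS2,Hi}.
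\end{itemize}

\subsection{Organization of the paper}\
\medskip

Section \ref{sec-pre} fixes notation and states the one sieve result that we quote. Section \ref{sec-AP} constructs the progressions and the guesses, Section \ref{sec-real} turns the progressions into runs, and Section \ref{sec-sieve} contains the sieve estimate. The saturation theorem is proved in Section \ref{sec-main}. Its applications to $\tau$ and $\omega$ are in Section \ref{sec-ind}, and sign patterns are treated in Section \ref{sec-sign}.

\section{Preliminaries}\label{sec-pre}

We write $\N=\{1,2,\ldots\}$ and $\Z_+=\N\cup\{0\}$. The letters $p$ and $\ell$ denote primes, and $p^a\,\|\,n$ means that $p^a\mid n$ and $p^{a+1}\nmid n$. The constants $C_0,C_1,\ldots$ are positive and absolute. A {\em linear form} is a function $m\mapsto am+b$ on $\N$ with $a,b\in\N$.

\subsection{Exponent patterns}\
\medskip

Let $\A$ be the free abelian group with basis $e_1,e_2,\ldots$. The {\em exponent pattern} of $n\in\N$ is
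\[
\sigma(n)=\sum_{p^a\|n,\ a\ge1}e_a\in\A.
\]
Define homomorphisms $\pi,\bar\omega:\A\to\Z$ and $\bar\tau:\A\to\Q_{>0}$ by
\[
\pi(e_a)=a,\qquad \bar\omega(e_a)=1,\qquad \bar\tau(e_a)=a+1,
\]
where $\Q_{>0}$ is a group under multiplication. Then $\Omega=\pi\circ\sigma$, $\omega=\bar\omega\circ\sigma$ and $\tau=\bar\tau\circ\sigma$.

For $a\in\N$ put
\[
\xi_a=e_1+e_a-e_{a+1}\in\ker\pi,
\]
and let $\K$ be the set of finite sums of the $\xi_a$. Repetitions and the empty sum are allowed.

\begin{lem}\label{lem-pattern}
\begin{enumerate}
\item For all $\alpha_1,\ldots,\alpha_k\in\ker\pi$ there are $T_0,\ldots,T_k\in\K$ with $T_j-T_0=\alpha_j$ for $1\le j\le k$.
\item Let $D,n\in\N$, and suppose that $\ell\,\|\,D$ for every prime $\ell$ dividing both $D$ and $n$. Then
\[
\sigma(n)=\sigma(Dn)-\sigma(D)+\sum_{\ell\mid D,\ \ell^a\|n,\ a\ge1}\xi_a .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) Modulo the group generated by the $\xi_a$ we have $e_a\equiv ae_1$, by induction on $a$. Hence this group is $\ker\pi$. Write $\alpha_j=\alpha_j^+-\alpha_j^-$ with $\alpha_j^{\pm}\in\K$, and take $T_0=\sum_i\alpha_i^-$ and $T_j=T_0+\alpha_j$.

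(2) A common prime $\ell$ with $\ell^a\,\|\,n$ contributes $e_1+e_a$ to $\sigma(D)+\sigma(n)$ and $e_{a+1}$ to $\sigma(Dn)$. Every other prime contributes equally to both.
\end{proof}

\subsection{The fundamental lemma of the sieve}\
\medskip

By Mertens' theorem there is $C_1$ such that
\begin{equation}\label{eq-mertens}
\sum_{w\le p\le z}\frac1p\le\log\frac{\log z}{\log w}+C_1\qquad(2\le w\le z).
\end{equation}
We need the fundamental lemma with an explicit dependence on the dimension $\kappa$.

\begin{thm}\cite[Theorem 6.9]{FI}\label{thm-FL}
Let $z\ge2$, let $S$ be a finite set, and let $S_p\subseteq S$ for each $p<z$. For squarefree $d$ with all prime factors below $z$, write
\[
\#\{m\in S:\ m\in S_p\text{ for all }p\mid d\}=\delta(d)X+\varepsilon_d,
\]
where $X>0$ and $\delta$ is multiplicative with $0\le\delta(p)<1$. Suppose that, for some $\kappa>0$ and $K>1$,
\[
\prod_{w\le p<z}(1-\delta(p))^{-1}\le K\Big(\frac{\log z}{\log w}\Big)^{\kappa}\qquad(2\le w<z).
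\]
Put $W=\prod_{p<z}(1-\delta(p))$. Then for every $\theta\ge9\kappa+1$,
\[
\Big|\#\Big(S\setminus\bigcup_{p<z}S_p\Big)-XW\Big|\le e^{9\kappa-\theta}K^{10}XW+\sum_{d\le z^\theta}|\varepsilon_d|.
\]
\end{thm}

\section{Arithmetic progressions in products of cyclic groups}\label{sec-AP}

In $\Z/p\Z$ one can choose a progression of each difference so that the $j$-th terms fill only about half of the group. In this section we multiply this saving by passing to a product.

\subsection{Many progressions on few points}\
\medskip

Let $k,R\in\N$, and let $q$ be the product of the first $R$ odd primes. For $0\le t<q$ let $x_t\in\{0,\ldots,q-1\}$ be the residue of $t^2$ modulo $q$. Put
\[
v(t,j)=(j,\ x_t+jt),\qquad V=\{v(t,j):0\le t<q,\ 0\le j\le k\},\qquad \nu=\#V.
\]
We regard $v(t,0),\ldots,v(t,k)$ as the points of the $t$-th progression. Note that $\nu\ge k+1\ge2$.

\begin{lem}\label{lem-few}
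Let $k\in\N$ and $A\ge1$. One can choose $R$ so that $\log q\ll k\log^2(2kA)$, with an absolute implied constant, and so that $B=\lceil A\log q\rceil$ satisfies
\begin{equation}\label{eq-many}
\frac q\nu>2(B+1)^{k+1}\log(B+2).
\end{equation}
\end{lem}

\begin{proof}
Fix $j$. Modulo an odd prime $p$, the polynomial $t^2+jt$ takes $(p+1)/2\le2p/3$ values. Hence the numbers $x_t+jt$ lie in at most $(2/3)^Rq$ classes modulo $q$. They also lie in $[0,(k+1)q)$. Summing over $j$ gives
\[
\frac q\nu\ge\frac{(3/2)^R}{(k+1)^2}.
\]
Take $R=\lceil Ck\log(2kA)\rceil$ with $C\ge2$. By Chebyshev's estimates, $\log q\ll R\log(2R)$. So the logarithm of the right side of \eqref{eq-many} is
\[
\ll k\log(2AR)\ll k\big(\log(2kA)+\log C\big).
\]
Thus \eqref{eq-many} holds when $C$ is a large absolute constant, and then $\log q\ll k\log^2(2kA)$.
\end{proof}

Observe that \eqref{eq-many} implies $k+1\le\nu\le q$ and $2B\le q$.

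\subsection{Guessing a colouring}\
\medskip

\begin{lem}\label{lem-guess}
Assume \eqref{eq-many}. Then there are numbers $g(t,j)\in\{0,\ldots,B\}$, for $0\le t<q$ and $0\le j\le k$, with the following property. Let $c:V\to\Z_+$ be any function such that
\begin{equation}\label{eq-half}
\max_{0\le j\le k}c(v(t,j))\le B\quad\text{for at least $q/2$ values of $t$.}
\end{equation}
Then there is $t$ such that $c(v(t,j))=g(t,j)$ for all $0\le j\le k$.
\end{lem}

\begin{proof}
Replacing $c$ by $\min(c,B+1)$ affects neither the hypothesis nor the conclusion. So there are at most $(B+2)^\nu$ functions to consider.

Choose the $g(t,j)$ independently and uniformly at random, and fix $c$ satisfying \eqref{eq-half}. Each $t$ counted in \eqref{eq-half} satisfies the conclusion with probability $(B+1)^{-k-1}$, and these events are independent. Hence the probability that the conclusion fails for some $c$ is at most
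\[
(B+2)^\nu\exp\Big(-\frac{q}{2(B+1)^{k+1}}\Big).
\]
This is less than $1$ by \eqref{eq-many}.
\end{proof}

\section{From arithmetic progressions to consecutive integers}\label{sec-real}

We keep the notation of Section \ref{sec-AP} and assume $k+1\le\nu\le q$. In this section we attach a linear form to each point and a run of consecutive integers to each progression.

\begin{de}
A family $(L_v)_{v\in V}$ of $\nu$ linear forms is {\em reduced} if there is $Q\in\N$, divisible by all primes up to $2\nu$, such that
\begin{enumerate}
\item all values of all the $L_v$ are coprime to $Q$;
\item for $p\nmid Q$, each $L_v$ has exactly one root modulo $p$, and these $\nu$ roots are distinct.
\end{enumerate}
\end{de}

The point of the next lemma is that $T_{t,j}$ may depend on the progression $t$, and not only on the point $v(t,j)$.

\begin{lem}\label{lem-real}
Let $b_0,\ldots,b_k\in\Z_+$, and let $T_{t,j}\in\K$ for $0\le t<q$ and $0\le j\le k$. Then there are a reduced family $(L_v)_{v\in V}$, linear forms $n_t$ and elements $\beta_t\in\A$ such that
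\begin{equation}\label{eq-real}
\sigma(n_t(m)+j)=\beta_t+b_je_1+T_{t,j}+\sigma\big(L_{v(t,j)}(m)\big)
\end{equation}
for all $t$, $j$ and all $m\in\N$.

If all $b_j$ are zero and each $T_{t,j}$ is a sum of at most $q$ terms from $\{\xi_1,\xi_2\}$, then the coefficients of the $L_v$ and the $n_t$ can be taken to be at most $\exp(q^{O(1)})$, with an absolute implied constant.
\end{lem}

\begin{proof}
\noindent\textbf{Step 1. The differences.}
Write each $T_{t,j}$ as a sum of terms $\xi_a$. To each term assign a prime $\ell>q$, using different primes for all the terms of all the $T_{t,j}$. We say that $\ell$ has {\em type} $(t,j,a)$.

Let $M=q!$. By the Chinese remainder theorem there is $u>M(k+1)q$ such that $u\equiv1\pmod M$ and
\[
u+Mt\equiv\ell\pmod{\ell^2}\quad\text{whenever $\ell$ has type $(t,j,a)$.}
\]
Put $D_t=u+Mt$. Then $\ell\,\|\,D_t$ for these primes $\ell$. As $D_t\equiv1\pmod M$, all prime factors of $D_t$ exceed $q$. For $t\ne t'$, all prime factors of $D_t-D_{t'}=M(t-t')$ are at most $q$. Hence the $D_t$ are pairwise coprime.

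For $v=(j,x)\in V$ put $y_v=ju+Mx$. These integers are distinct, because $0\le Mx<u$. Moreover
\begin{equation}\label{eq-AP}
y_{v(t,j)}=Mx_t+jD_t .
\end{equation}

\medskip
\noindent\textbf{Step 2. The runs.}
We impose congruences on a positive integer $s$. Let $p^b\,\|\,D_t$ with $b\ge1$. If $p$ has type $(t,j,a)$, we require
\[
s+Mx_t\equiv D_t(p^a-j)\pmod{p^{b+a+1}}.
\]
If $p$ has no type, we require
\[
s+Mx_t\equiv D_t\pmod{p^{b+1}}.
\]
Since the $D_t$ are coprime, there is just one condition for each such prime. Under these conditions
\[
n_t=\frac{s+Mx_t}{D_t}
\]
is a positive integer, and $s+y_{v(t,j)}=D_t(n_t+j)$ by \eqref{eq-AP}.

Recall that $p>q\ge k+1$. In the first case $n_t+j\equiv p^a\pmod{p^{a+1}}$. So $p^a\,\|\,n_t+j$, and $p$ divides none of the other numbers $n_t,\ldots,n_t+k$. In the second case $n_t\equiv1\pmod p$, so $p$ divides none of $n_t,\ldots,n_t+k$. By Lemma \ref{lem-pattern}(2),
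\begin{equation}\label{eq-divide}
\sigma(n_t+j)=\sigma(s+y_{v(t,j)})-\sigma(D_t)+T_{t,j}.
\end{equation}

\medskip
\noindent\textbf{Step 3. The fixed divisors.}
Let $\mathcal P$ be the set of primes that are at most $2\nu$, or divide some $D_t$, or divide some $y_v-y_{v'}$ with $v\ne v'$. For $p\in\mathcal P$, Step 2 confines $s$ to one class modulo $p^h$, where $h=0$ if $p$ divides no $D_t$. Let $h'$ be the least integer with $p^{h'}>\nu$. This class splits into $p^{h'}$ classes modulo $p^{h+h'}$, and one of them contains none of the $\nu$ numbers $-y_v$. We confine $s$ to such a class.

The exponent of $p$ in $s+y_v$ is now less than $h+h'$ and does not depend on $s$. So the part of $s+y_v$ composed of primes from $\mathcal P$ is a fixed integer $F_v$.

Put $\sigma_*=\sum_{v\in V}\sigma(F_v)$. Choose pairwise coprime $G_v\in\N$, with no prime factors in $\mathcal P$, such that
\[
\sigma(G_v)=\sigma_*-\sigma(F_v)+b_je_1\qquad\text{for }v=(j,x)\in V.
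\]
This is possible because the right side has non-negative coefficients. For each $p^a\,\|\,G_v$ with $a\ge1$ we require
\[
s+y_v\equiv p^a\pmod{p^{a+1}}.
\]
Then $p\nmid s+y_{v'}$ for $v'\ne v$, since $p\notin\mathcal P$.

\medskip
\noindent\textbf{Step 4. The forms.}
Together, our conditions say that $s\equiv s_0\pmod Q$, where $1\le s_0\le Q$ and the primes dividing $Q$ are those in $\mathcal P$ and those dividing the $G_v$. Each $D_t$ and each $F_vG_v$ divides $Q$. Hence
\[
n_t(m)=\frac{s_0+Qm+Mx_t}{D_t},\qquad L_v(m)=\frac{s_0+Qm+y_v}{F_vG_v}
\]
are linear forms. By Step 3, the values of $L_v$ are coprime to $Q$. If $p\nmid Q$, then $L_v$ has exactly one root modulo $p$. These roots are distinct, since $p$ divides no $y_v-y_{v'}$ with $v\neq v'$. So the family is reduced. For $v=v(t,j)$ we have
\[
\sigma(s_0+Qm+y_v)=\sigma_*+b_je_1+\sigma(L_v(m)).
\]
With \eqref{eq-divide}, this gives \eqref{eq-real} for $\beta_t=\sigma_*-\sigma(D_t)$.

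\medskip
\noindent\textbf{Step 5. The size of the coefficients.}
Under the additional hypothesis, make the smallest available choice at each stage. Step 1 uses at most $q^3$ primes, each of size $q^{O(1)}$, so $\log u\le q^{O(1)}$. Hence $\sum_{p\in\mathcal P}\log p\le q^{O(1)}$. For $p\in\mathcal P$, the modulus $p^{h+h'}$ is at most $\nu p^4$ times the largest power of $p$ dividing $\prod_tD_t$. So the product of these moduli is at most $\exp(q^{O(1)})$, and $\Omega(F_v)\le q^{O(1)}$. It follows that $\prod_vG_v$ is a product of $q^{O(1)}$ primes, counted with multiplicity, each of size $q^{O(1)}$. Thus $\log Q\le q^{O(1)}$, and the bound follows.
\end{proof}

\section{Prime factors of linear forms}\label{sec-sieve}

It is classical that $\nu$ linear forms without a fixed prime divisor infinitely often have only $O(\nu\log\nu)$ prime factors in total (see \cite[Chapter 10]{HR}). We need the following version. It is essential that $C_0$ does not depend on the forms.

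\begin{lem}\label{lem-sieve}
There are absolute constants $C_0,C_3\ge1$ with the following property. Let $(L_v)_{v\in V}$ be a reduced family of $\nu\ge2$ linear forms, and let $\rho_v\ge0$ with $\sum_v\rho_v=1$. For $J\in\Z_+$, call $m\in\N$ {\em $J$-good} if every $L_v(m)$ is squarefree and
\[
\omega(L_v(m))=J+c_v(m),\quad\text{where }c_v(m)\ge0\text{ and }\sum_v\rho_vc_v(m)\le C_0\log\nu.
\]
\begin{enumerate}
\item If $x\ge\exp(C_3\nu^3)$ and $x\ge\max_vL_v(1)^2$, then at least $x^{1/2}$ integers $m\le x$ are $0$-good.
\item If $x$ is large and $J=\lfloor\log\log x\rfloor$, then $\gg x(\log\log x)^{-\nu/2}$ integers $m\le x$ are $J$-good. Here the constants may depend on the family.
\end{enumerate}
\end{lem}

\begin{proof}
Throughout, $x$ satisfies the two inequalities in (1), with $C_3$ sufficiently large. In particular $L_v(m)\le x^{3/2}$ for $m\le x$. Let $Q$ be as in the definition of a reduced family, and put
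\[
C_2=20+20C_1,\qquad\theta=C_2\nu,\qquad z=x^{1/(8\theta)}.
\]
Call a tuple $\mathbf f=(f_v)_{v\in V}$ of positive integers {\em allowed} if $f=\prod_vf_v$ is squarefree, coprime to $Q$ and at most $x^{1/4}$, and all its prime factors are below $z$. Let $S(\mathbf f)$ be the set of $m\le x$ such that, for every $v$, the part of $L_v(m)$ composed of primes below $z$ equals $f_v$. These sets are disjoint for different $\mathbf f$. Let $c'_v(m)$ be the number of distinct primes $p\ge z$ dividing $L_v(m)$.

Given an allowed $\mathbf f$, define
\[
\delta(p)=\begin{cases}0,&p\mid Q,\\ 1/p,&p\mid f,\\ \nu/p,&\text{otherwise,}\end{cases}
\qquad W(\mathbf f)=\prod_{p<z}(1-\delta(p)).
\]
All primes up to $2\nu$ divide $Q$. So $\delta(p)\le1/2$ and $(1-\delta(p))^{-1}\le e^{2\nu/p}$. By \eqref{eq-mertens}, the hypothesis of Theorem \ref{thm-FL} on $\delta$ holds with $\kappa=2\nu$ and $K=e^{2C_1\nu}$, and
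\begin{equation}\label{eq-W}
W(\mathbf f)\ge(e^{C_1}\log x)^{-2\nu}.
\end{equation}
Also $\theta\ge9\kappa+1$ and $e^{9\kappa-\theta}K^{10}=e^{-2\nu}\le1/2$.

\medskip
\noindent\textbf{Claim:} {\em For a suitable absolute $C_0$ and each allowed $\mathbf f$, at least $xW(\mathbf f)/(8f)$ elements $m\in S(\mathbf f)$ satisfy $\sum_v\rho_vc'_v(m)\le C_0\log\nu$.}

\begin{proof}[Proof of claim]\renewcommand{\qedsymbol}{}
Write $X=x/f$ and $W=W(\mathbf f)$. By \eqref{eq-W} we have $XW\ge x^{2/3}$. Let $S$ be the set of $m\le x$ with $f_v\mid L_v(m)$ for all $v$. This condition defines one class modulo $f$. For $p<z$ define
\[
S_p=\begin{cases}\{m\in S:\ p^2\mid L_v(m)\},&\text{if }p\mid f_v,\\ \{m\in S:\ p\mid L_v(m)\text{ for some }v\},&\text{if }p\nmid f.\end{cases}
\]
A prime divides at most one of the $L_v(m)$, so $S(\mathbf f)=S\setminus\bigcup_{p<z}S_p$.

The elements of $S$ lying in $S_p$ for all $p\mid d$ are the integers up to $x$ in $d\delta(d)\le d$ classes modulo $fd$. Hence $|\varepsilon_d|\le d$ and $\sum_{d\le z^\theta}|\varepsilon_d|\le x^{1/4}$. Theorem \ref{thm-FL} gives
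\[
\#S(\mathbf f)\ge\tfrac12XW-x^{1/4}\ge\tfrac14XW.
\]

Now fix $v$ and a prime $\ell\nmid Q$ with $z\le\ell\le x^{1/4}$. Apply the same argument to $\{m\in S:\ell\mid L_v(m)\}$, with $X/\ell$ in place of $X$. We get
\[
\#\{m\in S(\mathbf f):\ \ell\mid L_v(m)\}\le\frac{2XW}{\ell}+x^{1/4}.
\]
Each $L_v(m)$ has at most $6$ prime factors above $x^{1/4}$. So by \eqref{eq-mertens},
\[
\sum_{m\in S(\mathbf f)}c'_v(m)\le2XW\big(\log(2\theta)+C_1\big)+x^{1/2}+6\,\#S(\mathbf f)\le\frac{C_0}2\,\#S(\mathbf f)\log\nu
\]
for an absolute $C_0$. Multiply by $\rho_v$, sum over $v$ and apply Markov's inequality. At least half of the elements of $S(\mathbf f)$ have the required property, and the claim follows.
\end{proof}

If $m\in S(\mathbf f)$ and some $L_v(m)$ is not squarefree, then $p^2\mid L_v(m)$ for some $p\ge z$. The total number of $m\le x$ for which this happens is at most
\begin{equation}\label{eq-square}
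\nu\sum_{z\le p\le x^{3/4}}\Big(\frac x{p^2}+1\Big)\le\frac{3\nu x}z.
\end{equation}
If $\omega(f_v)=J$ for all $v$, then every other $m$ counted in the claim is $J$-good, with $c_v(m)=c'_v(m)$.

\medskip
(1) Take all $f_v=1$. As $\log x\ge C_3\nu^3$, we have $z\ge48\nu(e^{C_1}\log x)^{2\nu}$. By \eqref{eq-W}, the bound \eqref{eq-square} is at most $xW(\mathbf f)/16$. So at least $xW(\mathbf f)/16\ge x^{1/2}$ integers $m\le x$ are $0$-good.

\medskip
(2) The implied constants may now depend on the family. By Mertens' theorem, $W(\mathbf f)\gg(\log x)^{-\nu}$ uniformly in $\mathbf f$. The bound \eqref{eq-square} is negligible. So it is enough to show that
\begin{equation}\label{eq-tuples}
\sum_{\mathbf f}\frac1f\gg\frac{(\log x)^\nu}{(\log\log x)^{\nu/2}},
\end{equation}
where the sum is over the allowed tuples with $\omega(f_v)=J$ for all $v$.

Let $w=\max(Q,10\nu^2)$ and $\Lambda=\sum_{w<p<z}1/p$, so that $\Lambda=J+O(1)$. Draw $\nu J$ primes from $(w,z)$ independently, giving $p$ the probability $1/(p\Lambda)$. For large $x$, two of them coincide with probability at most
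\[
\frac{(\nu J)^2}{2\Lambda^2}\sum_{p>w}\frac1{p^2}\le\frac1{10}.
\]
The expected logarithm of their product is at most $2\nu\log z\le\frac1{80}\log x$. So the product exceeds $x^{1/4}$ with probability at most $1/20$. In all other cases, cutting the sequence into $\nu$ blocks of length $J$ gives a tuple counted in \eqref{eq-tuples}. Each tuple comes from at most $(J!)^\nu$ sequences. Hence
\[
\sum_{\mathbf f}\frac1f\ge\frac12\Big(\frac{\Lambda^J}{J!}\Big)^\nu\gg\Big(\frac{e^J}{\sqrt J}\Big)^\nu
\]
by Stirling's formula. This proves \eqref{eq-tuples}.
\end{proof}

\section{A saturation theorem for exponent patterns}\label{sec-main}

\subsection{Statement of the results}\
\medskip

Fix $k\in\N$. For $n\in\N$ put
\[
\partial\sigma(n)=\big(\sigma(n+1)-\sigma(n),\ldots,\sigma(n+k)-\sigma(n)\big)\in\A^k,
\]
and let $N_k$ be the set of values that $\partial\sigma$ takes infinitely often. Let $\pi^{(k)}=\pi\times\cdots\times\pi:\A^k\to\Z^k$. A {\em section} is any map $\Phi:\Z^k\to\A^k$ with $\pi^{(k)}\circ\Phi=\mathrm{id}$. It need not be a homomorphism.

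\begin{thm}\label{main}
For every $k\in\N$ there are $B=B(k)$ and $C=C(k)$ with the following property. Let $\gamma^0\in\Z^k$, let $\Phi$ be a section, and let
\[
E=\{n\in\N:\ \partial\sigma(n)=\Phi(\gamma)\text{ for some }\gamma\in\Z^k\text{ with }\|\gamma-\gamma^0\|_\infty\le B\}.
\]
Then
\begin{enumerate}
\item $\#(E\cap[1,x])\gg x/(\log\log x)^C$ for all large $x$, with constants depending on $k$, $\gamma^0$ and $\Phi$;
\item the vector $(\sigma(n),\ldots,\sigma(n+k))$ is constant on some infinite subset of $E$.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor-sat}
For every $\gamma^0\in\Z^k$ there is $\gamma\in\Z^k$ with $\|\gamma-\gamma^0\|_\infty\le B(k)$ such that
\[
(\pi^{(k)})^{-1}(\gamma)\subseteq N_k.
\]
\end{cor}

\begin{proof}
Otherwise there is a section $\Phi$ with $\Phi(\gamma)\notin N_k$ for all such $\gamma$. This contradicts Theorem \ref{main}(2).
\end{proof}

\subsection{Proof of Theorem \ref{main}}\
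\medskip

\begin{proof}
Apply Lemma \ref{lem-few} with $A=2(k+1)C_0$. This gives $q$, $V$, $\nu$ and $B$, which depend only on $k$. Put $C=\nu/2$. Let $g(t,j)$ be as in Lemma \ref{lem-guess}, and define
\[
\rho_v=\frac{\#\{(t,j):\ v(t,j)=v\}}{(k+1)q}\qquad(v\in V).
\]

\medskip
\noindent\textbf{Claim:} {\em Let $(L_v)_{v\in V}$ be any reduced family, and let $m$ be $J$-good for these weights. Then there is $t$ such that}
\begin{equation}\label{eq-hit}
\sigma\big(L_{v(t,j)}(m)\big)=\big(J+g(t,j)\big)e_1\qquad(0\le j\le k).
\end{equation}

\begin{proof}[Proof of claim]\renewcommand{\qedsymbol}{}
Since $\nu\le q$, we have
\[
\sum_{t,j}c_{v(t,j)}(m)=(k+1)q\sum_v\rho_vc_v(m)\le(k+1)qC_0\log q\le\frac{qB}2.
\]
So the function $v\mapsto c_v(m)$ satisfies \eqref{eq-half}. By Lemma \ref{lem-guess} there is $t$ with $c_{v(t,j)}(m)=g(t,j)$ for all $j$. As the $L_v(m)$ are squarefree, \eqref{eq-hit} follows.
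\end{proof}

We now choose the family. Take $b_0,\ldots,b_k\in\Z_+$ with $b_j-b_0=\gamma^0_j$ for $1\le j\le k$. For each $t$ define $\gamma(t)\in\Z^k$ by
\[
\gamma(t)_j=\gamma^0_j+g(t,j)-g(t,0).
\]
Then $\|\gamma(t)-\gamma^0\|_\infty\le B$. Since $\Phi$ is a section, $\Phi(\gamma(t))_j-\gamma(t)_je_1$ lies in $\ker\pi$. By Lemma \ref{lem-pattern}(1) there are $T_{t,0},\ldots,T_{t,k}\in\K$ with
\[
T_{t,j}-T_{t,0}=\Phi(\gamma(t))_j-\gamma(t)_je_1\qquad(1\le j\le k).
\]
Let $L_v$, $n_t$ and $\beta_t$ be given by Lemma \ref{lem-real} for these $b_j$ and $T_{t,j}$.

Let $m$ be $J$-good, let $t$ satisfy \eqref{eq-hit}, and put $n=n_t(m)$. By \eqref{eq-real},
\begin{equation}\label{eq-final}
\sigma(n+j)=\beta_t+T_{t,j}+\big(b_j+J+g(t,j)\big)e_1\qquad(0\le j\le k).
\end{equation}
Hence for $1\le j\le k$,
\[
\sigma(n+j)-\sigma(n)=T_{t,j}-T_{t,0}+\gamma(t)_je_1=\Phi(\gamma(t))_j.
\]
That is, $n\in E$.

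There are only $q$ forms $n_t$, and each is injective and satisfies $n_t(m)\ll m$. Thus (1) follows from Lemma \ref{lem-sieve}(2). By Lemma \ref{lem-sieve}(1) there are infinitely many $0$-good integers, and infinitely many of them give the same $t$. For these, the right side of \eqref{eq-final} does not depend on $m$. This proves (2).
\end{proof}

\begin{rem}
By Lemma \ref{lem-few}, the proof gives $B(k)\ll k^2\log^2(2k)$ and $C(k)\le\exp(O(k\log^2(2k)))$.
\end{rem}

\section{Independence along consecutive integers}\label{sec-ind}

In this section we apply Theorem \ref{main} to functions that take all their values on a single fibre of $\pi$.

\subsection{Prescribed patterns}\
\medskip

\begin{thm}\label{thm-ind}
Let $G$ be an abelian group and $\varphi:\A\to G$ a homomorphism with $\varphi(\ker\pi)=G$. Put $F=\varphi\circ\sigma$. Then for all $k\in\N$, all $\alpha_1,\ldots,\alpha_k\in G$ and all large $x$, the system
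\[
F(n+j)=F(n)+\alpha_j\qquad(1\le j\le k)
\]
has $\gg x/(\log\log x)^{C(k)}$ solutions $n\le x$. Moreover, infinitely many solutions have the same value of $F(n)$.
\end{thm}

\begin{proof}
Each fibre of $\pi$ is a coset of $\ker\pi$, so $\varphi$ maps it onto $G$. Hence there is a section $\Phi$ with $\varphi(\Phi(\gamma)_j)=\alpha_j$ for all $\gamma$ and $j$. Apply Theorem \ref{main} with $\gamma^0=0$.
\end{proof}

\begin{thm}\label{thm-tau}
Let $k\in\N$, $r_1,\ldots,r_k\in\Q_{>0}$ and $a_1,\ldots,a_k\in\Z$. For all large $x$ there are $\gg x/(\log\log x)^{C(k)}$ integers $n\le x$ such that
\[
\tau(n+j)=r_j\,\tau(n)\quad\text{and}\quad\omega(n+j)=\omega(n)+a_j\qquad(1\le j\le k).
\]
Moreover, infinitely many solutions have the same values of $\tau(n)$ and $\omega(n)$.
\end{thm}

\begin{proof}
Consider the homomorphism $(\bar\tau,\bar\omega,\pi):\A\to\Q_{>0}\times\Z\times\Z$. It sends
\[
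e_3-2e_1\mapsto(1,-1,1),\qquad e_5-e_1-e_2\mapsto(1,-1,2).
\]
These two images generate $\{1\}\times\Z\times\Z$. Also $\bar\tau(e_{p-1})=p$ for every prime $p$. So the homomorphism is onto, and $\varphi=(\bar\tau,\bar\omega)$ maps $\ker\pi$ onto $\Q_{>0}\times\Z$. Now apply Theorem \ref{thm-ind}.
\end{proof}

Taking $r_j=1$ and $a_j=0$, we obtain \eqref{eq-runs} and the conjecture of Erd\H{o}s.

\begin{cor}
For every $k\in\N$ there are $d,w\in\N$ such that, for infinitely many $n$, each of $n,n+1,\ldots,n+k$ has exactly $d$ divisors and exactly $w$ distinct prime factors.
\end{cor}

\subsection{The longest run up to $x$}\
\medskip

\begin{thm}\label{thm-long}
There is an absolute constant $c>0$ such that, for all large $x$, the interval $[1,x]$ contains at least
\[
\frac{c\log\log x}{(\log\log\log x)^2}
\]
consecutive integers with the same number of divisors.
\end{thm}

\begin{proof}
Let $k\in\N$, and let $q$, $B$, $g(t,j)$ and $\rho_v$ be as in the proof of Theorem \ref{main}. Then $\log q\ll k\log^2(2k)$. Apply Lemma \ref{lem-real} with all $b_j=0$ and
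\[
T_{t,j}=\big(B-g(t,j)\big)(\xi_1+\xi_2).
\]
As $2B\le q$, the coefficients of the resulting forms are at most $\exp(q^{O(1)})$. By Lemma \ref{lem-sieve}(1) there is a $0$-good integer $m\le\exp(q^{O(1)})$. Let $t$ satisfy \eqref{eq-hit} with $J=0$.

We have $\xi_1+\xi_2=3e_1-e_3$, so $\bar\tau(\xi_1+\xi_2)=2$. By \eqref{eq-real},
\[
\tau(n_t(m)+j)=\bar\tau(\beta_t)\cdot2^{B-g(t,j)}\cdot2^{g(t,j)}=2^B\,\bar\tau(\beta_t)\qquad(0\le j\le k).
\]
Thus $\tau$ is constant on a run of $k+1$ integers below
\[
\exp(q^{O(1)})\le\exp\exp\big(C_4k\log^2(2k)\big).
\]
For $k=\lfloor c\log\log x/(\log\log\log x)^2\rfloor$, with $c$ small and $x$ large, this is at most $x$.
\end{proof}

\section{Sign patterns}\label{sec-sign}

Modulo a fixed integer, $\omega$ takes only finitely many values. So no sieve is needed, and we obtain positive density.

\begin{thm}\label{thm-sign}
Let $h\ge2$, $l\in\N$ and $a_1,\ldots,a_l\in\Z$. Then the set
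\[
\{n\in\N:\ \omega(n+i)\equiv a_i\pmod h\ \text{ for }1\le i\le l\}
\]
has positive lower natural density.
\end{thm}

\begin{proof}
Put $k=hl-1$. Let $(\alpha_0,\ldots,\alpha_k)$ be the concatenation of the $h$ words
\[
(a_1+b,\ldots,a_l+b),\qquad b=0,\ldots,h-1.
\]
Apply Lemma \ref{lem-few} with $A=h$, so that $B\ge h$, and let $g(t,j)$ be as in Lemma \ref{lem-guess}. Choose $y(t,j)\in\Z_+$ congruent to $\alpha_j-g(t,j)$ modulo $h$. Apply Lemma \ref{lem-real} with all $b_j=0$ and $T_{t,j}=y(t,j)\xi_1$.

Let $m\in\N$ be arbitrary, and let $c(v)\in\{0,\ldots,h-1\}$ be the residue of $\omega(L_v(m))$ modulo $h$. By Lemma \ref{lem-guess} there is $t$ with $c(v(t,j))=g(t,j)$ for all $j$. Since $\bar\omega(\xi_1)=1$, it follows from \eqref{eq-real} that
\[
\omega(n_t(m)+j)\equiv\bar\omega(\beta_t)+\alpha_j\pmod h\qquad(0\le j\le k).
\]
Take $b\in\{0,\ldots,h-1\}$ with $b\equiv-\bar\omega(\beta_t)\pmod h$. Then $n_t(m)+bl-1$ belongs to our set.

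So every $m\le x$ yields an element of size $O(x)$, and each element arises from at most $qh$ values of $m$. The theorem follows.
\end{proof}

The function $\Omega$ is completely additive, so dividing a progression by its difference does not change the differences of $\Omega$ along it. For this reason our construction moves only inside the fibres of $\pi^{(k)}$, and it does not identify the vector $\gamma$ in Corollary \ref{cor-sat}. In particular, we have not proved that $\Omega$ is constant on arbitrarily long runs. We end with the following question.

\begin{ques}
Is $N_k=\A^k$ for every $k$? In particular, are there arbitrarily long runs of consecutive integers with the same exponent pattern?
\end{ques}

\end{document}
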